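# Proper colourings of the triangular lattice with five or more colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\ge5$, the proper $q$-colourings of the triangular lattice carry exactly one measure of maximal entropy. Its correlations decay exponentially, and its entropy is given by the product formula predicted by Baxter in 1986. Uniqueness and exponential decay were known previously for $q\ge9$. The proof uses the star–triangle transformation to place the model in a family with complex weights, and to transport estimates across that family.

## 1. Introduction and results

### 1.1. Overview

Uniformly random proper $q$-colourings form the zero-temperature antiferromagnetic Potts model. On the triangular lattice, this model is frozen when $q=3$ and is expected to be critical when $q=4$. Baxter [1, 2] obtained its entropy by a nonrigorous Bethe ansatz calculation, and it has been believed since then that the model is disordered whenever $q\ge5$; see [14].

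Rigorous results have come from local contraction arguments. Dobrushin's criterion applies for $q\ge13$. The bound was lowered to $11$ by Salas and Sokal [14], to $10$ by Goldberg, Martin and Paterson [6], and to $9$ by Jalsenius [10], with computer assistance. To our knowledge, the values $5\le q\le8$ have remained open. We treat all $q\ge5$ together.

Our proof uses the star–triangle transformation, which Grimmett and Manolescu [7] combined with mixed lattices to carry estimates from one percolation model to another. Later developments [4, 8] concern models with positive association, which colourings lack. Here the colouring model is one member of a family indexed by a complex annulus. On the boundary of the annulus the weights are unitary, and estimates are easy. On its middle circle, the rows and columns of a mixed lattice may be interchanged. The maximum principle carries both kinds of information to the colouring model.

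Several ingredients are classical. The weights are those of Izergin and Korepin [9], written in the chromatic algebra [5]. Their normalization is the one suggested by the inversion method [15], and the functional relation of Section 3.4 is the first fusion relation of [12]. Analyticity and unitarity are combined in a similar way in scattering theory [13]. Following an eigenvalue from a degenerate limit is an idea used in [16, 3], and the interchange of the two directions of a torus underlies [17]. No Bethe ansatz, and no assumption about the zeros of eigenvalues, is made below.

The theorems are stated in Section 1.4. Section 2 contains the star–triangle transformation and its extension to real $q$. The proofs of the theorems occupy Section 3.

### 1.2. The model

The triangular lattice $\mathbb T$ has vertex set $\mathbb Z^2$, two vertices being adjacent if they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$. Its *coordinates* are the functions $v_1$, $v_2$, $v_1-v_2$ of $v\in\mathbb Z^2$. The graph distance $d(u,v)$ is the largest absolute difference of a coordinate.

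Let $\Omega$ be the set of maps $\sigma:\mathbb Z^2\to\{1,\dots,q\}$ that give distinct colours to adjacent vertices. For a translation-invariant probability measure $\nu$ on $\Omega$, write $H(\nu)$ for its entropy per vertex. Let $Z_n$ be the number of proper colourings of the subgraph induced on $\{1,\dots,n\}^2$. By the variational principle,
$$\lim_{n\to\infty}n^{-2}\log Z_n=\max_\nu H(\nu).$$
A maximizer is called a *measure of maximal entropy*.

### 1.3. Baxter's constant

Define $s\in(-1,0)$ and $t$ by
$$q=2-s-s^{-1},\qquad t=-s.$$
The condition $q\ge5$ means that $t\le t_*:=(3-\sqrt5)/2<0.382$. Let
$$\varphi(x)=\prod_{j\ge0}\frac{(1-s^{6j+2}x)(1-s^{6j+3}x)}{(1-s^{6j}x)(1-s^{6j+5}x)},\qquad \kappa(x)=\frac{\varphi(x)\varphi(s^3/x)}{t}.$$
Cancellation of factors gives
$$\varphi(x)\varphi(s^3x)=\frac{1-s^2x}{1-x},\qquad \frac{\varphi(x)\varphi(s^2x)}{\varphi(sx)}=\frac{1-sx}{1-x}.\tag{1.1}$$
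In the region $t^5<|x|<t^{-2}$, the function $\kappa$ has no zeros, and its only singularities are simple poles at $1$ and $s^3$. Baxter's constant is
$$W=\kappa(s)=-\frac1s\prod_{j\ge1}\frac{(1-s^{6j-3})(1-s^{6j-2})^2(1-s^{6j-1})}{(1-s^{6j-5})(1-s^{6j-4})(1-s^{6j})(1-s^{6j+1})}.$$
For example, $W=2.264\ldots$ when $q=5$.

### 1.4. Principal results

**Theorem 1.1.** *For every integer $q\ge5$, we have $Z_n^{1/n^2}\to W$ as $n\to\infty$.*

**Theorem 1.2.** *Let $q\ge5$ be an integer.*

(a) *There is a unique measure of maximal entropy $\mu$ on $\Omega$.*

(b) *There exists $\theta=\theta(q)<1$ with the following property. Let $\xi$ be a coordinate, $a\in\mathbb Z$ and $d\ge1$. If $F,G\in L^2(\mu)$ depend on the colours in $\{\xi\le a\}$ and $\{\xi\ge a+d\}$, respectively, then*
$$|\operatorname{cov}_\mu(F,G)|\le\theta^d\sqrt{\operatorname{var}_\mu(F)\operatorname{var}_\mu(G)}.$$

By uniqueness, $\mu$ is invariant under automorphisms of $\mathbb T$ and permutations of the colours. Part (b) therefore gives
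$$\bigl|\mu(\sigma_u=\sigma_v)-1/q\bigr|\le\theta^{d(u,v)}.$$
There is no sublattice order. Indeed, the translates of a periodic measure of maximal entropy average to $\mu$, which is mixing, so each of them equals $\mu$.

The papers [6, 10] prove strong spatial mixing in their ranges of $q$. We do not prove that property. We also make no claim about positive temperatures, or about Gibbs measures that are not of maximal entropy.

## 2. Star–triangle transformation

### 2.1. The weights

Until Section 2.3, $q\ge5$ is an integer. Square brackets denote indicators. A square face whose south-west, south-east, north-east and north-west corners have colours $a,b,c,d$ receives the weight
$$w_x(a,b,c,d)=\frac{[a\ne b\ne c\ne d\ne a]}{\kappa(x)}\Bigl(1+\alpha(x)[a=c]+\beta(x)[b=d]\Bigr),$$
where
$$\alpha(x)=\frac{x-s^2}{s(x-1)},\qquad \beta(x)=\alpha(s^3/x)=\frac{s(x-s)}{x-s^3}.$$
The weight is analytic on $t^5<|x|<t^{-2}$. It is invariant under reflection in either diagonal, while exchanging the diagonals replaces $x$ by $s^3/x$. Since $\alpha(s)=-1$ and $\beta(s)=0$, the choice $x=s$ gives proper colourings of $\mathbb T$, with weight $1/W$ per face.

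Consider functions of the proper colourings of a cycle, with the counting inner product. Let $R_i(x)$ be the operator that changes the colour of site $i$ from $a$ to $c$ with weight $w_x(a,b,c,d)$, where $d$ and $b$ are the colours of $i-1$ and $i+1$.

Let $P_i$ average over the admissible colours at $i$ when $b\ne d$, and vanish when $b=d$. Let $Q_i$ average when $b=d$, and vanish otherwise. These are orthogonal projections with $P_iQ_i=0$. There are $q-2$ and $q-1$ admissible colours in the two cases, whence
$$R_i(x)=\frac{\alpha(x)}{\kappa(x)}\left(1-P_i-Q_i+\frac{1-s^2x}{x-s^2}P_i+\frac{1-s^3x}{x-s^3}Q_i\right).\tag{2.1}$$
By (1.1), $\kappa(x)\kappa(1/x)=\alpha(x)\alpha(1/x)$, and $\alpha(x)/\kappa(x)\to1$ as $x\to1$. Therefore,
$$R_i(1)=1,\qquad R_i(x)R_i(1/x)=1,\qquad R_i(x)^*=R_i(\bar x).\tag{2.2}$$
In particular, $R_i(x)$ is unitary when $|x|=1$. Note also that $R_i(s^2)$ is a multiple of $P_i$.

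The first identity slides a triangle through a column of faces.

**Lemma 2.1.** *If $a\ne d$, then*
$$\sum_m w_{s^2x}(a,b,n,m)\,w_x(m,n,c,d)=[b,n,c\text{ distinct}]\;w_{sx}(a,b,c,d).$$

*Proof.* Both sides vanish unless the pentagon $a,b,n,c,d$ is properly coloured, so we assume that it is. Write $\alpha,\beta$ for the values of these functions at $x$, and $\alpha',\beta'$ for their values at $s^2x$. The colour $m$ has $q-3+[a=n]+[d=n]$ admissible values. They include $b$ unless $b=d$, and $c$ unless $a=c$. The left side, multiplied by $\kappa(x)\kappa(s^2x)$, is thus
$$\begin{aligned}&(q-3+\alpha+\beta')-\alpha[a=c]-\beta'[b=d]+\alpha\beta'[b=c]\\&\quad+[a=n]\bigl(1+(q-2)\alpha'+\alpha\alpha'\bigr)+[d=n]\bigl(1+(q-2)\beta+\beta\beta'\bigr).\end{aligned}$$
From the definitions,
$$\alpha+\frac1{\alpha'}=\beta'+\frac1\beta=2-q,\qquad(1+\alpha)(1+\beta')=4-q,\qquad \alpha\,\beta(sx)=\beta'\alpha(sx)=1.$$
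The second line of the expansion vanishes, and the first equals
$$-\alpha\beta'\,[b\ne c]\,\bigl(1+\alpha(sx)[a=c]+\beta(sx)[b=d]\bigr).$$
Finally, $-\alpha\beta'=\kappa(x)\kappa(s^2x)/\kappa(sx)$ by (1.1). ∎

**Proposition 2.2** (Star–triangle relation). *We have*
$$R_{i+1}(u)R_i(uv)R_{i+1}(v)=R_i(v)R_{i+1}(uv)R_i(u).\tag{2.3}$$

*Proof.* An entry of the right side is a sum over the central colour of a hexagon tiled by three faces. Orient each face so that its $\alpha$-diagonal meets the centre. The three parameters are then $u$, $v$ and $u'=s^3/(uv)$. The left side is the same tiling after a half-turn. Thus (2.3) says that the sum is unchanged by a half-turn of the boundary colours. This statement is symmetric under cyclic permutations of $u,v,u'$.

By (2.2), it holds when $u=1$ and when $u'=s^3$. When $u=s^2$, Lemma 2.1 reduces the sum to a multiple of one face $w_{sv}$, with properly coloured triangles attached to two opposite sides. This is invariant under the half-turn. Hence (2.3) holds whenever one of $u,v,u'$ lies in $\{1,s^2,s^3\}$.

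Multiply each $w_x$ by $\kappa(x)(x-1)(x-s^3)/x$, and fix a generic $v$. The difference of the two sides is now a Laurent polynomial in $u$, with exponents between $-2$ and $2$. It has six zeros, and so vanishes. ∎

### 2.2. Mixed lattices

Let $N\ge3$ and $z=(z_0,\dots,z_{N-1})$, with $|z_j|=1$ for all $j$. A row of $N$ faces, closed into a ring, has transfer matrix $T(x)=T_N(x;z)$ with entries
$$T(x)_{\tau,\sigma}=\prod_{j\in\mathbb Z/N\mathbb Z}w_{x/z_j}(\sigma_j,\sigma_{j+1},\tau_{j+1},\tau_j).$$
The ring is called *homogeneous* if $z\equiv1$.

An entry of $T(x)T(y)$ is the trace of a product of $N$ matrices indexed by the colours of the middle row. By (2.3), $R(x/y)$ intertwines these matrices with those for $T(y)T(x)$, and it is invertible for generic $x/y$. Together with the reflection symmetry of the faces, this gives
$$T(x)T(y)=T(y)T(x),\qquad T(x)^*=T(x^\dagger),\quad\text{where }x^\dagger=s^3/\bar x.\tag{2.4}$$

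We next write $r$ rows as a sequence of local moves. Lengthen the bottom cycle to $N+2r$ sites by a detour that climbs $r$ edges at column $0$ and comes straight back. Let $J_r$ send a function $F$ to the function equal to $F(\sigma)$ if the ascent and descent carry the same proper colouring, and to $0$ otherwise. Then $J_r^*J_r=(q-1)^r$.

Move the descent once around the ring, one face at a time, by means of the operators $R_i$. It then meets the ascent from the other side, and the detour is removed by $\tilde J_r^*$, where $\tilde J_r$ is a rotated copy of $J_r$. For $r=1$, suppressing the site indices, we obtain
$$T(x)=\tilde J_1^*\,R(x/z_{N-1})\cdots R(x/z_0)\,J_1.$$
Therefore $\|T(x)\|\le q-1$ when $|x|=1$. By (2.4) and the maximum principle,
$$\|T(x)\|\le q-1\qquad\text{on }\mathcal A=\{t^3\le|x|\le1\}.\tag{2.5}$$

For $r=2$, give the lower row parameter $s^2x$ and the upper row parameter $x$. Column $j$ is crossed by
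$$M_j=R_i(x/z_j)R_{i+1}(s^2x/z_j),$$
where $i$ is the middle site of the descent before the move, and $i+1$ is its middle site afterwards. Write $P^{(j)}=P_i$ and $P^{(j+1)}=P_{i+1}$. By Lemma 2.1,
$$(1-P^{(j+1)})M_jP^{(j)}=0,\tag{2.6}$$
and
$$S(x):=T(x)T(s^2x)-T(sx)=\tilde J_2^*(1-P^{(N)})M_{N-1}\cdots M_0J_2.\tag{2.7}$$

To check (2.7), fix $\sigma$ and $\tau$, and let $e_j$ be the vector $m\mapsto[\sigma_j,m,\tau_j\text{ distinct}]$. The matrix of column $j$ sends $e_j$ to $w_{sx/z_j}(\sigma_j,\sigma_{j+1},\tau_{j+1},\tau_j)e_{j+1}$. Inserting the projection onto $e_0$ into the trace therefore yields $T(sx)_{\tau,\sigma}$.

### 2.3. Connection patterns

We shall need to vary $q$ continuously. A *diagram from $m$ to $n$* is a set partition of $m$ points on the inner boundary of an annulus and $n$ points on its outer boundary, which can be drawn without crossings. Diagrams are composed by gluing, with a factor $q$ for each block that loses contact with the boundary. The adjoint exchanges the two boundaries. A block is *propagating* if it meets both.

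For integer $q$, a diagram acts on functions of colourings: its entry is $1$ if every block is monochromatic, and $0$ otherwise. The indicator of proper colourings of a cycle is a combination of diagrams. So is every operator introduced above, when extended by zero to improper colourings. This holds because no term of $w_x$ uses both diagonals.

Distinct diagrams act by linearly independent matrices when $q$ is large. Apart from the scalar factors $\kappa$, all coefficients are rational in $s$. The operator identities above are therefore identities between diagrams, valid for all real $q\ge5$.

For $k\ge0$, let $E_n^k$ have as basis the diagrams from $k$ to $n$ with exactly $k$ propagating blocks. Diagrams act on the spaces $E^k_n$, $n\ge1$, by composition, the result being zero if the number of propagating blocks falls below $k$. Let $\langle b',b\rangle$ be the coefficient of the identity diagram in $b'^*b$. Adjoint diagrams act as adjoints for this form. We use the following theorem.

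**Theorem 2.3** (Jones [11]). *For real $q>4$, the form on each $E_n^k$ is positive definite.*

Jones states this in terms of the boundaries of the thickened blocks, with loop weight $\delta=\sqrt q>2$. In his notation, $E^0$ is the ordinary Temperley–Lieb module, $E^1$ is one of the modules $V^{0,\pm}$, and $E^k=\bigoplus_{\omega^k=1}V^{k,\omega}$ for $k\ge2$. By Euler's formula, the two conventions differ by a positive rescaling of the basis vectors.

It follows that (2.1)–(2.7) hold in the spaces $E^k$ for all real $q\ge5$. We shall refer to these spaces, together with the spaces of functions of colourings, as *representations*.

**Lemma 2.4.** *Let $q\ge5$ be an integer. The space of functions on $\{1,\dots,q\}^N$ has a filtration $F^0\subseteq\dots\subseteq F^N$, invariant under diagrams, in which $F^0\cong E_N^0$. For $k\ge1$, the space $F^k/F^{k-1}$ is a quotient of a direct sum of copies of $E_N^k$.*

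*Proof.* Let $F^k$ be spanned by the ranges of the diagrams to $N$ with at most $k$ propagating blocks. Then $F^N$ is the whole space. The natural surjection $E_N^0\to F^0$ preserves the forms, so it is injective by Theorem 2.3.

Let $k\ge1$. For each function $v$ of $k$ colours, $b\mapsto bv$ defines a homomorphism $E_N^k\to F^k/F^{k-1}$. The images span the quotient, since a diagram with $k$ propagating blocks has the same range as the diagram obtained by keeping one inner point from each such block and deleting the other inner points. ∎

## 3. Uniqueness and exponential decay

### 3.1. The two estimates

By (2.4), the operators $T(x)$ have a common orthonormal eigenbasis in every representation. An *eigenvalue* is a function $f$ such that $T(x)\psi=f(x)\psi$ for a member $\psi$ of this basis. Eigenvalues are counted with multiplicity. Let
$$\mathcal A_0=\{t^2\le|x|\le t\}.$$
This set contains the point $s$, and also the *middle circle* $|x|=t^{3/2}$, on which $x^\dagger=-x$.

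**Proposition 3.1.** *Let $q\ge5$ be an integer. There exist $\theta<1$ and $C<\infty$ such that the following holds for all large $N$ and all $z$. On functions of colourings, one eigenvalue $f_0$ satisfies $|f_0-1|\le C(2t)^N$ on $\mathcal A_0$. All other eigenvalues satisfy $|f|\le\theta$ on $\mathcal A_0$.*

The second estimate concerns a perturbed model. Fix $r\ge1$ and a real function $g$ of the colours in $\{0,\dots,r\}^2$. Take a homogeneous ring with $N=nr$, and divide a band of $r$ rows into $n$ blocks of $r\times r$ faces. Let $D_n(h,y)$ be the transfer matrix of this band with face weights $w_y$, and with an additional factor $e^{hg}$ for each block. For $L\ge1$, put
$$B_n(h,y)=T(y)^LD_n(h,y)T(y)^L,\qquad \ell=2L+r.$$

**Proposition 3.2.** *Let $q\ge5$ be an integer. There exist $C=C(q,r,g)$, real numbers $m_L$, and a sequence $\delta_L\to0$ such that, for large $L$, integers $k\ge1$ and real $h$ with $|h|\le t^{k/2}$,*
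$$\limsup_{n\to\infty}\frac1n\log\|B_n(h,s)\|\le m_Lh+C\bigl(t^k|h|+t^{-k}h^2\bigr)+\delta_L.$$

These propositions are proved in Sections 3.5 and 3.3, respectively.

### 3.2. Proof of Theorems 1.1 and 1.2

We first show that every translation-invariant $\nu$ satisfies
$$r\ell\bigl(H(\nu)-\log W\bigr)+h\,\nu(g)\le\limsup_{n\to\infty}\frac1n\log\|B_n(h,s)\|,\qquad h\in\mathbb R.\tag{3.1}$$

Consider a horizontal strip of $K\ell$ rows of faces, with free top and bottom. Weight its proper colourings by $e^{hg}$ for each block of $K$ bands, placed as in $B_n^K$. Let $\lambda$ be the spectral radius of the nonnegative matrix that advances this strip by $r$ columns. The entropy of $\nu$ in a rectangle is at least $H(\nu)$ times the number of vertices, so Jensen's inequality gives
$$\log\lambda\ge K\bigl(r\ell H(\nu)+h\nu(g)\bigr).$$
The trace of the $n$th power of this matrix is
$$W^{NK\ell}\langle\mathbf 1,B_n(h,s)^K\mathbf 1\rangle\le W^{NK\ell}q^N\|B_n(h,s)\|^K.$$
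The upper limit of the $n$th root of this trace is $\lambda$. Take logarithms, divide by $K$, and let $K\to\infty$ to obtain (3.1).

*Proof of Theorem 1.1.* By (2.5) and (3.1) with $h=0$, every $\nu$ has $H(\nu)\le\log W$.

On a large homogeneous ring, $T(s)$ is a nonnegative matrix with simple dominant eigenvalue $f_0(s)$. Hence $f_0(s)>0$, and the unit eigenvector $\psi$ may be taken non-negative. Let $X=T(s)/f_0(s)$, which is normal. The formula
$$\mu_N(\sigma^0,\dots,\sigma^m)=\psi(\sigma^m)X_{\sigma^m,\sigma^{m-1}}\cdots X_{\sigma^1,\sigma^0}\,\psi(\sigma^0)$$
defines a translation-invariant law on proper colourings of the infinite cylinder. Its entropy per row is $N\log W+\log f_0(s)$. By subadditivity of entropy, every weak limit of the $\mu_N$ has entropy at least $\log W$. ∎

*Proof of Theorem 1.2.* Let $\nu$ and $\nu'$ have entropy $\log W$. Apply (3.1) to $\nu$ with $h>0$, and to $\nu'$ with $-h$. On adding, the terms $\pm m_Lh$ of Proposition 3.2 cancel, leaving
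$$\nu(g)-\nu'(g)\le2C\bigl(t^k+t^{-k}h\bigr)+2\delta_L/h.$$
Let $L\to\infty$, then $h\downarrow0$, and then $k\to\infty$. Since $g$ is an arbitrary local function, $\nu=\nu'$. This proves (a), and it shows also that $\mu_N\to\mu$.

By uniqueness, $\mu$ has all the symmetries of $\mathbb T$. For (b), it therefore suffices to take $\xi=v_2$, with $F$ and $G$ local. Let $\tilde F$ and $\tilde G$ be their centred conditional expectations under $\mu_N$, given rows $a$ and $a+d$ respectively. By the Markov property,
$$\operatorname{cov}_{\mu_N}(F,G)=\langle\tilde G\psi,X^d\tilde F\psi\rangle.$$
The vector $\tilde F\psi$ is orthogonal to $\psi$ and has squared norm at most $\operatorname{var}_{\mu_N}(F)$, and similarly for $G$. On $\psi^\perp$, the norm of $X$ is at most $\theta/f_0(s)$. Let $N\to\infty$. ∎

### 3.3. Proof of Proposition 3.2

We allow $h$ to be complex, with $|h|\le1$. The constants $C$ below depend only on $q$, $r$ and $g$.

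*The outer circle.* Let $|y|=1$. As in Section 2.2,
$$D_n(h,y)=\tilde J_r^*U_n(h)\cdots U_1(h)J_r,$$
where $U_i(h)$ moves the descent across the $i$th block. This operator involves only $2r+1$ sites, and $U_i(0)$ is unitary. Hence $\|U_i(h)\|\le1+C|h|$, and
$$\|B_n(h,y)\|\le q^\ell e^{Cn|h|}.\tag{3.2}$$

*The middle circle.* Let $|y|=t^{3/2}$. Reflection of a row changes its parameter from $y$ to $y^\dagger=-y$. Thus $\operatorname{Tr}(B_nB_n^*)$ is the partition function of a mixed lattice on a torus with $N$ columns. It has $\ell$ rows of parameter $y$ and $\ell$ rows of parameter $-y$. One band carries the factors $e^{hg}$, and its mirror image carries their complex conjugates.

Reflect this torus in the main diagonal, an operation that preserves each face weight. We find that
$$\|B_n(h,y)\|^2\le\operatorname{Tr}(B_nB_n^*)=\operatorname{Tr}\Theta^n\le q^{2\ell}\|\Theta\|^n.$$
Here $\Theta$ is $T_{2\ell}(y;z)^r$, for a fixed $z\in\{-1,1\}^{2\ell}$, with the additional factors inserted in just two blocks.

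Prescribing the colours in these blocks amounts to inserting diagonal projections before, between and after the $r$ factors $T_{2\ell}(y;z)$. The number of such colourings does not depend on $L$. By (2.5),
$$\bigl\|\Theta-T_{2\ell}(y;z)^r-h\Theta_1(y)-\bar h\Theta_2(y)\bigr\|\le C|h|^2,$$
where $\Theta_1,\Theta_2$ are analytic on $\mathcal A$, with norms at most $C$.

Let $\psi$ be the unit eigenvector of $f_0$ for this ring; it does not depend on $y$. By Proposition 3.1, $T_{2\ell}(y;z)^r$ is within $C(2t)^{2\ell}$ of $\psi\psi^*+\Gamma$, where $\Gamma$ acts on $\psi^\perp$ and $\|\Gamma\|\le\theta$. Perturbation of a simple largest singular value gives, for any operator $E$,
$$\|\psi\psi^*+\Gamma+E\|\le1+\operatorname{Re}\langle\psi,E\psi\rangle+C\|E\|^2.$$
Define
$$m(y)=\tfrac12\langle\psi,\Theta_1(y)\psi\rangle+\tfrac12\overline{\langle\psi,\Theta_2(-y^\dagger)\psi\rangle}.$$
This function is analytic on $\mathcal A$, and $|m|\le C$. Since $-y^\dagger=y$ on the middle circle, we have there
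$$\|B_n(h,y)\|\le q^\ell\exp\Bigl\{n\bigl(\operatorname{Re}(hm(y))+C|h|^2+\delta_L\bigr)\Bigr\},\tag{3.3}$$
with $\delta_L=C(2t)^{2\ell}$.

*Transport to $y=s$.* Let $h$ be real with $|h|\le t^{k/2}$, and set $h(y)=h\,(s/y)^k$. The operator
$$e^{-nh(y)m(y)}B_n(h(y),y)$$
is analytic on $t^{3/2}\le|y|\le1$. By (3.2), its norm on the outer circle is at most $q^\ell e^{Cnt^k|h|}$. By (3.3), its norm on the middle circle is at most $q^\ell e^{n(Ct^{-k}h^2+\delta_L)}$. The maximum principle at $y=s$ proves the claim, with $m_L=\operatorname{Re}m(s)$. ∎

### 3.4. The fusion estimate

It remains to prove Proposition 3.1. The main step is to show that the operator $S$ of (2.7) is small, uniformly in $q$.

**Lemma 3.3.** *For every real $q\ge5$, every $z$, and every representation,*
$$\|S(x)\|\le32(2t)^{N-3}\qquad\text{whenever }\ \sqrt t/1.01\le|x|\le1.01\sqrt t.$$

*Proof.* The function $S$ is analytic on $t^2\le|x|\le1/t$. By (2.4),
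$$S(x)^*=S(s/\bar x).\tag{3.4}$$
We bound it on the boundary of this annulus, and then locate $2N$ zeros inside.

Let $|x|=1/t$. By (2.1), $R_i(s^{-2})$ is, apart from its scalar normalization, the operator
$$G_i=1-P_i-Q_i+\gamma Q_i,\qquad\gamma=\frac{t^2(1+t)}{1+t^5}\in[t^2,1].$$
Write $u=x/z_j$. By (2.3),
$$G_{i+1}M_j=R_i(s^2u)R_{i+1}(u)G_i.$$
Since $s^2u\bar u=1$, it follows from (2.2) that $M_j^*G_{i+1}M_j=G_i$. Thus the quadratic form $G$ is conserved as the descent travels around the ring. Now $t^2(1-P_i)\le G_i\le1-P_i$, so that
$$\|(1-P^{(N)})M_{N-1}\cdots M_0\|\le1/t.$$
By (2.7), $\|S(x)\|\le(q-1)^2/t\le4t^{-3}$. By (3.4), the same bound holds when $|x|=t^2$.

By (2.6), each $M_j$ in (2.7) may be replaced by $(1-P^{(j+1)})M_j$. This factor vanishes at $x=z_j$, where $M_j=R_{i+1}(s^2)$ is a multiple of $P^{(j+1)}$. Hence $S$ vanishes at the points $z_j$, counted with multiplicity, and by (3.4) at the points $sz_j$ also. Therefore $S(x)/\prod_jp(x/z_j)$ is analytic, where
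$$p(x)=\frac{(x-1)(x-s)}{x}=x-(1-t)-\frac tx.$$

On $|x|=1/t$, the function $|p|^2$ is concave in $\cos(\arg x)$, and the minimum of $|p|$ is $(1-t)(1+t^2)/t$. The same minimum holds on $|x|=t^2$, since $p(s/x)=p(x)$. In the region of the lemma, $|p|\le1.01(1+t)$. For $t\le t_*$,
$$\frac{1.01\,t(1+t)}{(1-t)(1+t^2)}\le2t.$$
The maximum principle gives $\|S(x)\|\le4t^{-3}(2t)^N$. ∎

### 3.5. Proof of Proposition 3.1

*Step 1: a dichotomy.* For a Laurent series $u=\sum u_nx^n$, write
$$\|u\|_0=\sum_n|u_n|t^{n/2},\qquad \|u\|_1=\sum_n|u_n|\max\{t^{n/2},t^{5n/2}\}.$$
Let $f=1+u$ be an eigenvalue in any representation, and let $e(x)=f(x)f(s^2x)-f(sx)$. Lemma 3.3 and Cauchy's estimate give
$$\|e\|_0\le\varepsilon_N:=10^4(2t)^{N-3}.$$
Moreover,
$$u(x)-u(sx)+u(s^2x)=e(x)-u(x)u(s^2x).$$
The $n$th coefficient on the left is $(1-s^n+s^{2n})u_n$, and $1-s^n+s^{2n}\ge\frac34\max\{1,t^{2n}\}$. Since $\|\cdot\|_0$ is submultiplicative,
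$$\tfrac34\|u\|_1\le\varepsilon_N+\|u\|_1^2.$$

Call $f$ *principal* if $\|f-1\|_1\le\frac12$. We have shown that a principal eigenvalue satisfies
$$\|f-1\|_1\le4\varepsilon_N.\tag{3.5}$$
Henceforth $N$ is so large that $4\varepsilon_N\le\frac14$ for all $t\le t_*$. This is possible because $2t_*<1$.

*Step 2: there is exactly one principal eigenvalue.* Fix $N$, $z$ and $k$. In the diagram basis of $E_N^k$, the matrix $T(x)$ is an explicit scalar function times a polynomial in $x$. The coefficients of this polynomial commute and are continuous in $t$. The multiset of eigenvalues is therefore continuous in $t$, locally uniformly in the interior of $\mathcal A$. By Step 1, $\|f-1\|_1$ never lies in $(\frac14,\frac12]$. Hence the number of principal eigenvalues in $E_N^k$ is constant on $(0,t_*]$.

To compute it, let $t\to0$, with $x$ in the region
$$\tfrac12t^{5/2}\le|x|\le2t^{1/2}.$$
Here $\kappa(x/z_j)=q(1+O(q^{-1/2}))$. Of the two families $\alpha(x/z_j)$ and $\beta(x/z_j)$, one is $O(1)$ and the other is $O(q^{1/2})$. Call the diagonals of the latter family *heavy*.

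Write each indicator of inequality as $1$ minus an indicator of equality, and expand $T(x)\prod_j\kappa(x/z_j)$. This is a sum of diagrams, indexed by sets of sides and diagonals. A diagram $d$ with $b$ nonpropagating blocks satisfies $dd^*d=q^bd$, so that $\|d\|\le q^{b/2}$.

For a nonempty set, $b\le2N-1$. The heavy diagonals are vertex-disjoint, and each joins the two boundaries. If $m\ge1$ of them are used, then $b\le2N-2m$ and the coefficient is $O(q^{m/2})$. Every nonempty set therefore contributes $O(q^{N-1/2})$.

The empty set contributes $q^N\Pi$, where $\Pi$ is an orthogonal projection. It has rank one on $E_N^0$, and it vanishes on $E_N^k$ for $k\ge1$. Thus $\|T(x)-\Pi\|\to0$ uniformly in the region. By Cauchy's estimate, $E_N^0$ has one principal eigenvalue, and the other $E_N^k$ have none.

By Lemma 2.4, for every integer $q\ge5$ there is exactly one principal eigenvalue $f_0$ on functions of colourings. The first claim of the proposition follows from (3.5).

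*Step 3: the other eigenvalues.* Fix $q$, and take any sequence of nonprincipal eigenvalues, with $N\to\infty$ and arbitrary $z$. By (2.5), a subsequence converges locally uniformly in the interior of $\mathcal A$, to $f$ say. This implies convergence in $\|\cdot\|_1$, so $f\not\equiv1$. By (2.4), Lemma 3.3 and the identity theorem,
$$f(x^\dagger)=\overline{f(x)},\qquad\text{and}\qquad f(x)f(s^2x)=f(sx)\quad\text{for }t<|x|<1.\tag{3.6}$$

Suppose $f\not\equiv0$. By (3.6), $f$ is not constant. The formula $f(x)=f(sx)/f(s^2x)$ continues it meromorphically across the unit circle. On that circle $(sx)^\dagger=s^2x$, and therefore $|f|=1$. By the first relation of (3.6), the same holds on $|x|=t^3$. Consequently $|f|\le1$ on $\mathcal A$, and $f$ has a zero $\zeta$ in its interior.

We may take $\zeta\in\mathcal A_0$. Indeed, if $|\zeta|<t^2$, we replace it by the zero $\zeta^\dagger$, whose modulus exceeds $t$. If $|\zeta|>t$, then $s\zeta\in\mathcal A_0$ is a zero by (3.6).

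Let $\mathcal G$ be the Green function of $\mathcal A$, with singularity $-\log|x-\zeta|$. By the maximum principle, $|f(x)|\le e^{-\mathcal G(x,\zeta)}$. Hence
$$\max_{\mathcal A_0}|f|\le\theta_0:=\max_{x,\zeta\in\mathcal A_0}e^{-\mathcal G(x,\zeta)}<1.$$
This holds trivially if $f\equiv0$. Since the sequence was arbitrary, the second claim of the proposition holds for any $\theta\in(\theta_0,1)$ and all large $N$. ∎
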